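\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\X{\mathcal X}\def\G{\mathcal G}
\def\Nil{\mathrm{Nil}}\def\Wh{\mathrm{Wh}}\def\Perf{\mathrm{Perf}}
\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\End{\mathrm{End}}\def\Ker{\mathrm{Ker}}
\def\fl{\longrightarrow}
\newcommand{\sect}[1]{\vskip24pt\noindent{\bf #1}\par\nobreak\vskip10pt}
\newcommand{\stat}[2]{\vskip10pt\noindent{\bf #1:} {\sl #2}\vskip10pt}
\newcommand{\pf}[1][Proof]{\noindent{\bf #1:} }
\def\cqfd{\hfill$\square$\vskip10pt}
\begin{document}

\centerline{\bf Nil groups of regular rings: the exact vanishing range}
\vskip36pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} Vogel's conjecture, announced as a theorem in 2025, asserts that the Nil groups of a regular ring vanish even when the ring is not coherent. We disprove it and find the optimal statement that replaces it. For $d$-regular rings, which include all rings of weak global dimension at most $d$, the group $\Nil_i$ vanishes for $i\geq d-1$, and it can be non-zero in every lower degree. Optimality comes from a von Neumann regular ring with $K_i\neq0$ for all $i\leq-2$. We give applications to group rings and Whitehead groups.
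\vskip10pt
\noindent{\bf Keywords:} Nil groups, regular rings, d\'evissage, negative K-theory, Whitehead groups.

\noindent{\bf Mathematics Subject Classification (2020):} 19D35, 19D50, 16E10, 16E50

\sect{Introduction.}

Let $A$ be a ring and let $S$ be an $A$-bimodule which is flat as a left module. The non-connective K-theory of the tensor algebra splits:
$$K_{i+1}(T_A(S))=K_{i+1}(A)\oplus\Nil_i(A,S),\qquad i\in\Z.$$
For $i\geq0$ the second summand is the reduced K-group of the exact category of pairs $(P,\theta)$, where $P$ is a finitely generated projective right module and $\theta:P\to P\otimes_AS$ is nilpotent ([W], [V1]). We write $\Nil_i(A)$ for $\Nil_i(A,A)$. This is Bass's group $NK_{i+1}(A)$.

If $A$ is regular coherent, then $\Nil_i(A,S)=0$ for $i\geq0$ ([W], [V1], [BL]), and also for $i=-1$ by the work of Efimov [E]. Many group rings are not coherent, and for this reason Vogel introduced a wider notion. Consider the smallest class of right $A$-modules which contains the finitely generated projective ones, is closed under filtered colimits, and has the two-out-of-three property for short exact sequences. The ring $A$ is {\sl regular} if this class contains every module. Rings of finite weak global dimension are regular.

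The vanishing of Nil groups for all regular rings was first stated in the manuscript [V0]. The proof there was incomplete, and the statement became known as Vogel's conjecture (see also [Bi]). It is the main theorem of [V2], where it is asserted in all degrees. Our first result is an elementary counterexample.

\stat{Theorem 1}{Over any countable field there is an algebra $A$ of weak global dimension at most $2$ such that $\Nil_0(A)\neq0$.}

By the Bass--Heller--Swan formula, the Whitehead group $\Wh_1^A(\Z)$ is then non-zero. So Theorem 2, Theorem 3 and the Conjecture in the introduction of [V2] are false as stated.

To see what is true, we measure how regular a ring is. A module is {\sl of type FP} if it has a finite resolution by finitely generated projective modules. It is {\sl ind-FP} if it is a filtered colimit of modules of type FP. For $d\geq0$, we call $A$ {\sl $d$-regular} if every right $A$-module $M$ has a resolution
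$$0\fl L_d\fl\cdots\fl L_0\fl M\fl0$$
by ind-FP modules. Such a ring is regular. The $0$-regular rings are the regular coherent ones. Every ring of weak global dimension $\leq d$, or of global dimension $\leq d+1$, is $d$-regular.

\stat{Vanishing Theorem 2}{Let $A$ be a $d$-regular ring and $S$ a left-flat $A$-bimodule. Then $\Nil_i(A,S)=0$ for all $i\geq d-1$. In particular $K_i(A)\simeq K_i(A[t])$ for all $i\geq d$.}

This follows from a statement about dg rings. We grade homologically, and we write $K(B,A)$ for the cofiber of $K(A)\to K(B)$. A map from a ring $A$ to a dg ring $B$ is {\sl $m$-coconnective} if, for every right $A$-module $M$, the homology of $M\otimes_A^L(B/A)$ lies in degrees $\leq-m$. Here $B/A$ is the cone of $A\to B$.

\stat{D\'evissage Theorem 3}{Let $A$ be $d$-regular and let $A\to B$ be $m$-coconnective, with $m\geq1$. Then $K_j(B,A)=0$ for all $j\geq d-m$.}

For $d=0$ this range is due to Efimov [E], after Burklund and Levy [BL] had treated connective K-theory. Their arguments use a bounded t-structure on perfect complexes, and the standard t-structure provides one only when $d=0$. The introduction of [E] asks for an extension to t-structures that are compatible with compact objects only up to a shift. Theorem 3 gives one for derived categories of $d$-regular rings.

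The range in Theorem 2 is exact for every $d$, because of the following example.

\stat{Theorem 4}{There is a countable von Neumann regular $\Q$-algebra $V$ such that $K_i(V)\neq0$ and $\Nil_i(V)\neq0$ for every $i\leq-2$.}

\stat{Corollary 5}{For $d\geq0$, the ring $V[\Z^d]$ has weak global dimension $\leq d$ and global dimension $\leq d+1$, and $\Nil_i(V[\Z^d])\neq0$ for every $i\leq d-2$. Moreover there is a regular ring $A$ with $\Nil_i(A)\neq0$ for every $i\in\Z$.}

Thus $\Nil_i$ vanishes on all rings of weak global dimension $\leq d$ if and only if $i\geq d-1$. Theorem 4 also shows that the vanishing for regular coherent rings, quoted in all degrees from [V1] in [V2], holds in general only for $i\geq-1$. Regular coherent rings have $K_{-1}=0$ ([Sc], [AGH]), and we know of no earlier example with $K_{-2}\neq0$. The closest results concern abelian categories. Neeman [N] found one with $K_{-2}\neq0$, and Efimov [E] showed that d\'evissage can fail for $K_{-2}$. These examples suggested that Vogel's conjecture is false.

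We turn to groups. Let $\Wh^A(G)$ be the cofiber of the assembly map $BG_+\wedge K(A)\to K(A[G])$. Let $\G_0$ consist of the trivial group. For $r\geq1$, let $\G_r$ be the smallest class which contains $\G_{r-1}$ and is closed under filtered unions, and under amalgamated products and HNN extensions along subgroups belonging to $\G_{r-1}$. These classes are contained in the class $\overline{\rm Cl}$ of [V2].

\stat{Theorem 6}{(a) Let $A$ be regular noetherian and let $G$ have cohomological dimension $\leq n$, with $n\geq1$. Then $\Nil_i(A[G],S)=0$ for all left-flat $S$ and all $i\geq n-2$.

(b) If $A$ is $d$-regular and $G\in\G_r$, then $\Wh_j^A(G)=0$ for $j\geq d+r-1$. This bound is optimal for all $d\geq0$ and $r\geq1$.

(c) If $A$ is regular noetherian and $G\in\G_r$, then $\Wh^A_j(G)=0$ for $j\geq r-2$.}

For instance, $NK_1(\Z[G])=0$ for every group of cohomological dimension $2$, and the classical Whitehead group of every group in $\G_3$ is trivial. We do not decide whether $\Wh^\Z(G)$ vanishes for all $G$ in $\overline{\rm Cl}$. The Farrell--Jones conjecture predicts that it does, and our examples do not contradict that conjecture.

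Theorem 1 is proved in Section 1. Section 2 collects the properties of $d$-regular rings. Theorems 2 and 3 are proved in Section 3, Theorem 4 and Corollary 5 in Section 4, and Theorem 6 in Section 5. From [V2] we use only definitions.

\sect{1. A nilpotent element with non-zero trace.}

Modules are right modules unless otherwise stated, and $k$ is a countable field. A {\sl trace} on a $k$-algebra is a linear form $\tau$ with $\tau(uv)=\tau(vu)$. Traces of nilpotent elements in rings of finite global dimension were studied by Lenzing [L].

Let $R_0\subset R_1\subset\cdots$ be $k$-algebras, where the unit $e_n$ of $R_n$ need not be the unit of $R_{n+1}$. The {\sl unital union} of the $R_n$ is the algebra $k\oplus\bigcup R_n$ obtained by adjoining a unit to their union.

\stat{1.1 Lemma}{Let $A$ be the unital union of the $R_n$. For $n$ large, a given $A$-linear map $A^p\to A^q$ is the direct sum of a map with finitely generated projective kernel and cokernel, and of a map $(e_nA)^p\to(e_nA)^q$ given by a matrix over $R_n$.}

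\pf Write the matrix as $\lambda+f$, with $\lambda$ over $k$ and $f$ over $R_n$. It acts by $\lambda$ on $((1-e_n)A)^p$ and by $e_n\lambda+f$ on $(e_nA)^p$.\cqfd

\stat{1.2 Lemma}{Let $R$ be a countable $k$-algebra with a trace $\tau$, and let $f,g,h$ be matrices over $R$ with $fg=0$ and $gh=0$. Then $R$ is a corner of a countable $k$-algebra $R'$ such that $\tau$ extends to a trace on $R'$, and such that there are a column $a$ and a row $b$ over $R'$ with
$$g=ab,\qquad fa=0,\qquad bh=0.$$}

\pf Let $N$ be the left $R$-module generated by the entries of a column $a=(a_i)$, with relations $fa=0$. Let $M$ be the right $R$-module generated by the entries of a row $b=(b_j)$, with relations $bh=0$. Since $fg=0$ and $gh=0$, the formula $\langle ua_i,b_jv\rangle=ug_{ij}v$ defines a bimodule map $N\otimes_kM\to R$. Put
$$R'=\begin{pmatrix}R&N\\ M&k\oplus(M\otimes_RN)\end{pmatrix}.$$
The product is that of a Morita context: $nm=\langle n,m\rangle$ and $mn=m\otimes n$, so that
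\begin{gather*}
n(m\otimes n')=\langle n,m\rangle n',\qquad(m\otimes n)m'=m\langle n,m'\rangle,\\
(m\otimes n)(m'\otimes n')=m\langle n,m'\rangle\otimes n'.
\end{gather*}
The three required equations hold by construction.

Extend $\tau$ by zero on $M$, $N$ and the summand $k$, and put $\tau(m\otimes n)=\tau(\langle n,m\rangle)$. This is well defined because $\tau(\langle n,m\rangle r)=\tau(r\langle n,m\rangle)$. We have $\tau(mn)=\tau(nm)$, and
$$\tau\bigl((m\otimes n)(m'\otimes n')\bigr)=\tau\bigl(\langle n',m\rangle\langle n,m'\rangle\bigr)$$
is symmetric in the two factors. The other cases of the trace identity are immediate.\cqfd

\pf[Proof of Theorem 1] Start with $R_0=k[x]/(x^2)$ and the trace given by $\tau(1)=0$ and $\tau(x)=1$. Apply Lemma 1.2 repeatedly to get $R_0\subset R_1\subset\cdots$. By countability we can arrange that every triple $(f,g,h)$ with $fg=0$ and $gh=0$ over some $R_n$ is treated at some stage. Let $A$ be the unital union. The trace extends to $A$ by $\tau(1)=0$.

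We claim that the kernel of every map $A^p\to A^q$ is flat. By Lemma 1.1 it suffices to consider the kernel $Z$ of a matrix $f$ over $R_n$ acting on $(e_nA)^p$. We use the equational criterion for flatness. Let $g$ be a matrix whose columns lie in $Z$, and let $h$ be a column over $A$ with $gh=0$. Choose $e=e_{n'}$ with $ge=g$. The triple $(f,g,eh)$ has been treated, so $g=ab$ with $fa=0$ and $beh=0$. Then
$$g=(e_na)(be),\qquad e_na\in Z,\qquad(be)h=0.$$
This proves the claim. So finitely presented modules have flat dimension $\leq2$, and $A$ has weak global dimension $\leq2$.

The function $(P,\theta)\mapsto\tau({\rm tr}\,\theta)$, where tr is the Hattori--Stallings trace, is additive on short exact sequences of nilpotent endomorphisms. It vanishes on the objects $(P,0)$ and equals $1$ on $(A,x)$. Hence $\Nil_0(A)\neq0$.\cqfd

\noindent{\bf 1.3 Remark:} This example contradicts Corollary 4.10 of [V2]. The step of [V2] that we cannot justify is in Lemma 4.8. A map is lifted there along a homology equivalence, and the lift is said to define a $\Lambda$-action. Its compatibility with the action already given on $H'$ is not verified.

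\sect{2. $d$-regular rings.}

Let $D(A)$ be the derived $\infty$-category of $A$. For a complex $X$ we write $X\leq n$ if its homology lies in degrees $\leq n$, and similarly $X\geq n$. A module is of type FP if and only if it is perfect as a complex.

Let $\X_n$ be the class of $X\in D(A)$ such that every map from a perfect complex to $X$ factors through a perfect complex $Q\leq n$. Clearly $\X_n\subset\X_{n+1}=\X_n[1]$.

\stat{2.1 Lemma}{(a) The class $\X_n$ is closed under filtered colimits and extensions.

(b) If $X\in\X_n$ and $X\geq c$, with $c\leq n$, then $X$ is a filtered colimit of perfect complexes with homology in degrees $[c,n]$.}

\pf (a) Filtered colimits are clear, since perfect complexes are compact. Let $X'\to X\to X''$ be a triangle with $X'$ and $X''$ in $\X_n$, and let $P\to X$ be a map with $P$ perfect. Factor $P\to X''$ through a perfect $Q''\leq n$, and let $P'$ be the fiber of $P\to Q''$. The induced map $P'\to X'$ factors through a perfect $Q'\leq n$. Then $P\to X$ factors through the homotopy pushout of $Q'\leftarrow P'\to P$, which is an extension of $Q''$ by $Q'$.

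(b) Represent $X$ by a complex which is zero in degrees $<c$. Let $Q\leq n$ be a finite complex of finitely generated projective modules. A chain map $Q\to X$ factors through the quotient of $Q$ by its terms of degree $<c$, and this quotient has homology in $[c,n]$. So the perfect complexes with homology in $[c,n]$ are cofinal in the filtered category of all perfect complexes over $X$. The colimit of that category is $X$.\cqfd

\stat{2.2 Lemma}{A module $M$ lies in $\X_d$ if and only if it has a resolution of length $d$ by ind-FP modules. In particular, $A$ is $d$-regular if and only if all its modules lie in $\X_d$.}

\pf By Lemma 2.1, the modules in $\X_0$ are exactly the ind-FP modules. If $L_*$ is a resolution as in the statement, then $M$ is an iterated extension of the $L_i[i]\in\X_d$.

Conversely, let $M\in\X_d$. Let $F$ be the part in degrees $<d$ of a free resolution of $M$, and let $Z$ be the $d$-th syzygy. The triangle $M\to Z[d]\to F[1]$ gives $Z[d]\in\X_d$. So $Z$ is ind-FP.\cqfd

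\stat{2.3 Proposition}{(a) A ring is $0$-regular if and only if it is regular coherent.

(b) A ring of weak global dimension $\leq d$, or of global dimension $\leq d+1$, is $d$-regular.

(c) If $A$ is $d$-regular and $G$ has homological dimension $\leq n$, then $A[G]$ is $(d+n)$-regular.

(d) If $A$ is regular noetherian and $G$ has cohomological dimension $\leq n$, with $n\geq1$, then $A[G]$ is $(n-1)$-regular.}

\pf (a) A ring is regular coherent if and only if its finitely presented modules are of type FP. A finitely presented ind-FP module is a direct summand of a module of type FP, so it is of type FP. Every module is a filtered colimit of finitely presented ones.

(b) Flat modules are ind-FP by Lazard's theorem, which settles the first case. In the second case a $d$-th syzygy has projective dimension $\leq1$, so it is the cokernel of an injective map of free modules. It is then the filtered colimit of the cokernels of the restrictions of this map to suitable finitely generated free summands. These cokernels are of type FP.

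(c) Let $M$ be an $A[G]$-module and let $C_*$ be a flat $\Z[G]$-resolution of $\Z$ of length $n$. With the diagonal action, $M\otimes_\Z C_*$ is a resolution of $M$. The module $M\otimes_\Z\Z[G]\simeq M\otimes_AA[G]$ lies in $\X_d$, because induction is exact and preserves ind-FP modules. By Lazard's theorem each $M\otimes_\Z C_i$ lies in $\X_d$. Hence $M\in\X_{d+n}$.

(d) Now take $C_*$ free of length $n$. The terms of $M\otimes_\Z C_*$ have the form $N_i\otimes_AA[G]$. Such a term is the filtered union of the submodules $N'\otimes_AA[G]$, with $N'\subset N_i$ finitely generated, and these are of type FP. As in (b), the cokernel of the last differential is a filtered colimit of cokernels of injective maps between such submodules, so it is ind-FP. This shortens the resolution by one.\cqfd

\sect{3. The Vanishing Theorem.}

In this section a dg ring is an associative algebra in $D(\Z)$, and tensor products, pullbacks and colimits are derived. Non-connective K-theory commutes with filtered colimits and has localization sequences [Sc]. We also use the following results.

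\vskip6pt
(K1) For a dg ring $B$, the group $K_j(B)$ is a natural direct summand of $K_{j+1}(B[t^{\pm1}])$, and the splitting exists on the level of spectra ([Ba], [Sa]).

(K2) Let $C=A\times_BB'$ be a pullback of dg rings. The maps $A\to B\leftarrow B'$ factor, under $C$, through a map of dg rings $B''\to B$ such that $K$ takes the square formed by $C,A,B',B''$ to a pullback square. The canonical map $A\otimes_CB'\to B''$ is an equivalence of $(A,B')$-bimodules ([LT1, Main Theorem], [LT2, Theorem 1.1]).

(K3) $K(T_A(S),A)\simeq\Sigma K(A\oplus S[-1],A)$, where $A\oplus S[-1]$ is the trivial square-zero extension [LT2, Theorem D].
\vskip6pt

Fix a ring $A$. For a complex $N$ of left $A$-modules, write $N\preceq n$ if $M\otimes_AN\leq n$ for every right module $M$. This condition is stable under extensions and filtered colimits. It implies $W\otimes_AN\leq w+n$ for every complex $W\leq w$, since $W$ is the colimit of its truncations $\tau_{\geq-p}W$. So for bimodules, $N\preceq n$ and $N'\preceq n'$ imply $N\otimes_AN'\preceq n+n'$. By definition, $A\to B$ is $m$-coconnective when $B/A\preceq-m$.

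We call $A\to C$ {\sl augmented} if a retraction $C\to A$ of dg rings is given. Its fiber $I$ is equivalent to $C/A$ as an $A$-bimodule. For a right $C$-module $W$ and a left $C$-module $W'$, the skeleta of the bar construction over $A$ give an exhaustive increasing filtration of $W\otimes_CW'$ with quotients
$$W\otimes_A(I[1])^{\otimes_Ap}\otimes_AW',\qquad p\geq0.\eqno(1)$$
For a $C$-module $X$ we put $\overline X=X\otimes_CA$. Brackets $[-,-]$ denote homotopy classes of maps.

\stat{3.1 Lemma}{Let $A\to C$ be augmented and $m$-coconnective, with $m\geq1$. Let $X$ be a perfect $C$-module with $\overline X\geq0$.

(a) $[X,W]_C=0$ for every $C$-module $W\leq-1$.

(b) If $M\in D(A)$ and $M\leq m-2$, every map $\overline X\to M$ is the reduction of a map $X\to M\otimes_AC$.

(c) If $\overline X\leq m-2$, then $X\simeq\overline X\otimes_AC$.}

\pf (a) Since $X$ is perfect, $[X,W]_C=0$ for all $W\leq-n$ when $n$ is large. We descend on $n\geq1$. For $W\leq-n$, consider the triangle of $C$-modules
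$$W\otimes_CI\fl W\fl W\otimes_CA.$$
By (1), we have $W\otimes_CI\leq-n-m$ and $W\otimes_CA\leq-n$. So $[X,W\otimes_CI]_C=0$ by induction. Also $[X,W\otimes_CA]_C=[\overline X,W\otimes_CA]_A=0$, because $\overline X\geq0$.

(b) View $M$ as a $C$-module through the augmentation. The given map corresponds to a $C$-linear map $X\to M$. The obstruction to lifting it along $M\otimes_AC\to M$ lies in $[X,M\otimes_AI[1]]_C$. This group is zero by (a), since $M\otimes_AI[1]\leq-1$.

(c) Lift the identity of $\overline X$ by (b), and let $Y$ be the cone of the lift. Then $Y$ is perfect and $\overline Y=0$. As $C\leq0$, some shift $Y'$ of $Y$ satisfies $Y'\leq-1$. By (a), $[Y',Y']_C=0$, so $Y=0$.\cqfd

The next proposition is where regularity is used.

\stat{3.2 Proposition}{Let $A$ be $d$-regular and let $A\to C$ be augmented and $m$-coconnective, with $m\geq d\geq2$. Then $K_0(A)\to K_0(C)$ is onto.}

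\pf Let $X$ be a perfect $C$-module. After a shift, $\overline X$ has homology in degrees $[0,\ell]$ for some $\ell\geq0$. We show by induction on $\ell$ that the class of $X$ comes from $K_0(A)$. If $\ell\leq m-2$, this follows from Lemma 3.1(c).

Suppose $\ell\geq m-1$, so that $\ell\geq d-1\geq1$. Put $M=H_0(\overline X)$ and $W=\tau_{\geq1}\overline X$. In the triangle
$$M[-1]\fl W\fl\overline X$$
we have $M[-1]\in\X_{d-1}\subset\X_\ell$ and $\overline X\in\X_\ell$. By Lemma 2.1, $W$ is a filtered colimit of perfect complexes $W_\alpha$ with homology in $[1,\ell]$. Let $q_\alpha:\overline X\to Q_\alpha$ be the cofiber of $W_\alpha\to\overline X$. The colimit of the $q_\alpha$ is the canonical map $q:\overline X\to M$.

Since $m\geq2$, Lemma 3.1(b) lifts $q$ to a map $X\to M\otimes_AC$. As $X$ is compact, this lift factors through a map $g:X\to Q_\alpha\otimes_AC$. The maps $\overline g$ and $q_\alpha$ become homotopic in $M$. As $\overline X$ is compact, they are homotopic after enlarging $\alpha$.

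Let $X'$ be the fiber of $g$. Then $\overline{X'}\simeq W_\alpha$, so the induction hypothesis applies to $X'[-1]$. Finally $[X]=[X']+[Q_\alpha\otimes_AC]$ in $K_0(C)$.\cqfd

We now trade one degree of K-theory for one degree of coconnectivity. This idea is present in [V2, Section 4] and in [E]. The tower below is a variant of Efimov's, with the base ring kept fixed.

\stat{3.3 Lemma}{Let $A\to B$ be $m$-coconnective, with $m\geq1$. There is a sequence of dg rings $A=B_0\to B_1\to\cdots$ with colimit $B$, and there are augmented $(m+1)$-coconnective maps $A\to C_n$, such that
$$K(B_{n+1},B_n)\simeq\Sigma K(C_n,A).$$}

\pf Suppose that a factorization $A\to B_n\to B$ has been constructed, and that the fiber $N_n$ of $B_n\to B$ satisfies $N_n\preceq-m-1$. This holds for $n=0$, since $N_0=(B/A)[-1]$.

Put $C_n=A\times_BB_n$. The identity of $A$ and the map $A\to B_n$ define $A\to C_n$. This map is augmented by the first projection, whose fiber is $N_n$. So it is $(m+1)$-coconnective. Let $B_{n+1}\simeq A\otimes_{C_n}B_n$ be the dg ring given by (K2). Its structure map from $A$ agrees with $A\to B_n\to B_{n+1}$, and
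$$K(B_{n+1},B_n)\simeq K(A,C_n)\simeq\Sigma K(C_n,A).$$

We estimate $N_{n+1}$. The pullback square gives $B_n/C_n\simeq B/A$ as left $C_n$-modules. Hence $B_{n+1}/A\simeq A\otimes_{C_n}(B/A)$, and $N_{n+1}$ is the fiber of the action map
$$A\otimes_{C_n}(B/A)\fl B/A.$$
This map is an equivalence on the step $p=0$ of the filtration (1). So, as a left $A$-module, $N_{n+1}$ has an exhaustive filtration with quotients
$$(N_n[1])^{\otimes_Ap}\otimes_A(B/A),\qquad p\geq1.$$
It follows that $N_{n+1}\preceq-2m\leq-m-1$, and the construction continues.

The square formed by $C_n,A,B_n,B$ is also a pushout of complexes. So $B_n\to B_{n+1}$ factors through a map of complexes $B\to B_{n+1}$ which is a section of $B_{n+1}\to B$. Therefore the colimit of the $B_n$ is $B$.\cqfd

\pf[Proof of Theorem 3] First let $d\geq2$. We prove by induction on $j\geq0$ that $K_j(B,A)=0$ for every $m$-coconnective map $A\to B$ with $m\geq\max(1,d-j)$, where for $j=0$ the map is assumed to be augmented.

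For $j=0$, the augmentation makes $K_0(B,A)$ the cokernel of $K_0(A)\to K_0(B)$, and Proposition 3.2 applies. For $j\geq1$, Lemma 3.3 and the induction hypothesis give
$$K_j(B_{n+1},B_n)=K_{j-1}(C_n,A)=0.$$
So $K_j(B_n,A)=0$ for all $n$, and $K_j(B,A)=0$ in the colimit.

Now let $d\geq0$ and $j\geq d-m$ be arbitrary. Choose $n\geq0$ with $d+n\geq2$ and $j+n\geq1$. The ring $A[\Z^n]$ is $(d+n)$-regular by Proposition 2.3(c), and $A[\Z^n]\to B[\Z^n]$ is $m$-coconnective. So $K_{j+n}(B[\Z^n],A[\Z^n])=0$. By (K1), $K_j(B,A)$ is a direct summand of this group.\cqfd

\pf[Proof of Theorem 2] Since $S$ is left-flat, $A\to A\oplus S[-1]$ is $1$-coconnective. By (K3), $\Nil_i(A,S)=K_i(A\oplus S[-1],A)$. Apply Theorem 3.\cqfd

\noindent{\bf 3.4 Remark:} If $A$ is regular noetherian, all the rings $A[\Z^n]$ are $0$-regular. Theorem 3 and (K1) then give the known fact [BL] that $K(B,A)=0$ for every $1$-coconnective map $A\to B$.

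\sect{4. Von Neumann regular rings and negative K-theory.}

We first transfer the negative K-theory of an isolated singularity to a regular coherent ring. We then make this ring von Neumann regular without changing its K-theory. Tensor products are no longer derived unless this is indicated, and $k$ is again a countable field.

\stat{4.1 Proposition}{Let $R$ be a finitely generated commutative Gorenstein $k$-algebra with finitely many singular points. There is a countable regular coherent $k$-algebra $B$ such that $K_i(B)\simeq K_i(R)$ for $i\leq-2$ and $NK_i(B)\simeq NK_i(R)$ for $i\leq-1$.}

\pf A finitely generated $R$-module $X$ is {\sl maximal Cohen--Macaulay} (MCM) if $\Ext^i_R(X,R)=0$ for all $i>0$. List the MCM modules up to isomorphism as $X_0=R,X_1,X_2,\dots$. Let $B$ be the unital union of the algebras $\End_R(X_0\oplus\cdots\oplus X_n)$. The functor
$$h(Y)=\bigoplus_j\Hom_R(X_j,Y)$$
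from $R$-modules to $B$-modules is left exact. It takes MCM modules to finitely generated projective modules.

We check that $B$ is regular coherent; the argument is due to Auslander. By Lemma 1.1, it suffices to show that the cokernel of $h(\varphi)$ is of type FP for every map $\varphi$ of MCM modules. For this it suffices that $h(\Ker\,\varphi)$ be of type FP. By [AB] there is an exact sequence
$$0\fl P\fl Y\fl\Ker\,\varphi\fl0$$
with $Y$ MCM and $P$ of finite projective dimension. The groups $\Ext^{i}_R(X_j,-)$, $i>0$, vanish on finitely generated modules of finite projective dimension. So $h$ is exact on this sequence and on a finite projective resolution of $P$. This gives the required resolution of $h(\Ker\,\varphi)$.

Let $e\in B$ be the identity of $X_0$, so that $eBe=R$. There is a localization sequence
$$\Perf(R)\fl\Perf(B)\fl\Perf(\Gamma),$$
where the dg algebra $\Gamma$ is the cone of $Be\otimes_R^LeB\to B$. Thus $\Gamma\geq0$ and $H_0(\Gamma)=B/BeB$.

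MCM modules are projective at the regular points of $R$. So the quotient of $\Hom_R(X_i,X_j)$ by the maps factoring through a free module is supported at the singular points, and has finite dimension. Hence $H_0(\Gamma)$ is a filtered union of finite-dimensional algebras.

For a connective dg ring, the groups $K_i$ with $i\leq1$ depend only on $H_0$ [LT1, Lemma 2.4]. For a finite-dimensional algebra, $K_i=0$ for $i<0$ and $NK_i=0$ for $i\leq0$, by nil-invariance in these degrees. So the same holds for $\Gamma$. The localization sequence and its tensor product with $k[t]$ now give the result.\cqfd

In the next lemma we adjoin a universal left inverse to a map, as in Bergman [Be]. We describe the new ring as a localization, in the manner of [NR].

\stat{4.2 Lemma}{Let $B$ be a countable regular coherent $k$-algebra, and let $a:F\to Q$ be an injective map of finitely generated projective $B$-modules. There is a map $B\to B'$ of countable $k$-algebras such that:

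(a) $B'$ is flat as a left $B$-module, and $a\otimes_BB'$ is split injective;

(b) $B'$ is regular coherent;

(c) $K(B)\to K(B')$ and $K(B[t])\to K(B'[t])$ are equivalences.}

\pf Let $\Lambda=\left(\begin{smallmatrix}k&Q\\0&B\end{smallmatrix}\right)$. A $\Lambda$-module is a pair $X=(U,M)$, consisting of a vector space and a $B$-module, together with a linear map $U\to\Hom_B(Q,M)$. The modules $(k,Q)$ and $(0,F)$ are finitely generated projective. Define $T$ by the exact sequence
$$0\fl(0,F)\stackrel{\sigma}{\fl}(k,Q)\fl T\fl0,$$
where $\sigma$ is given by $a$. Then ${\rm RHom}_\Lambda(T,X)$ is the two-term complex $U\to\Hom_B(F,M)$. In particular $\End_\Lambda(T)=k$ and $\Hom_\Lambda(T,(0,M))=0$.

Let $L$ be the localization of $D(\Lambda)$ which kills the compact object $T$. We claim:
$$\hbox{if $X$ is a module with $\Hom_\Lambda(T,X)=0$, then $LX$ is a module.}\eqno(2)$$
Form the universal extension
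$$0\fl X\fl X_1\fl\Ext^1_\Lambda(T,X)\otimes_kT\fl0.$$
Since $\End_\Lambda(T)=k$, the connecting map for $\Hom_\Lambda(T,-)$ is bijective. So $\Hom_\Lambda(T,X_1)=0$, and $\Ext^1_\Lambda(T,X)\to\Ext^1_\Lambda(T,X_1)$ is zero. Iterate, and let $X_\infty$ be the union. Then ${\rm RHom}_\Lambda(T,X_\infty)=0$ and $X_\infty/X$ is built from copies of $T$. So $LX=X_\infty$, which proves (2). Note that $X_\infty$ is countable if $X$ is.

Since $L\sigma$ is invertible, $L(0,B)$ is a compact generator of the localized category. Its endomorphism dg algebra $B'$ is the second component of $L(0,B)$. By (2) it is an ordinary countable algebra. So the localized category is $D(B')$, and the localization functor $\Phi:D(\Lambda)\to D(B')$ sends $X$ to the second component of $LX$. It preserves colimits, perfect complexes and projective modules, and $\Phi(0,M)=M\otimes_B^LB'$.

(a) By (2), $M\otimes_B^LB'$ is a module for every module $M$. So $B'$ is left-flat. The map $\Phi(\sigma)$ is invertible and factors through $a\otimes_BB'$, which is therefore split injective.

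(b) Let $N$ be a finitely presented $B'$-module. The corresponding local object of $D(\Lambda)$ is the module $(\Hom_B(F,N),N)$. Write it as a filtered colimit of finitely presented $\Lambda$-modules. This shows that $N$ is a direct summand of $H_0\Phi(X)$ for some finitely presented $X=(U,M)$. Here $U$ has finite dimension and $M$ is finitely presented.

If there is a non-zero map $T\to X$, replace $X$ by its cokernel. This lowers $\dim U$. It does not change $H_0\Phi(X)$, since $H_0\Phi$ is right exact and kills $T$. So we may assume $\Hom_\Lambda(T,X)=0$, and then $\Phi(X)$ is a module by (2).

The module $X$ is perfect. Indeed, it is an extension of $(U,0)$ by $(0,M)$, where $M$ is of type FP and $(k,0)=(k,Q)/(0,Q)$. Hence $\Phi(X)$ is of type FP, and so is $N$.

(c) Let $E$ be the endomorphism dg algebra of $T$, and let $k'$ be $k$ or $k[t]$. There is a localization sequence
$$K(k'\otimes_kE)\fl K(k'\otimes_k\Lambda)\fl K(k'\otimes_kB').$$
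The homology of $E/k$ is concentrated in degree $-1$, so $k'\to k'\otimes_kE$ is $1$-coconnective. By Remark 3.4, the first term is $K(k')$. The two components of a $\Lambda$-module identify the middle term with $K(k')\oplus K(k'\otimes_kB)$. The first component of $T$ is $k$, so the first map projects to the identity of $K(k')$. Hence $K(k'\otimes_kB)\to K(k'\otimes_kB')$ is an equivalence.\cqfd

\stat{4.3 Proposition}{Every countable regular coherent $k$-algebra $B$ maps to a countable von Neumann regular $k$-algebra $V$ in such a way that $K(B)\simeq K(V)$ and $K(B[t])\simeq K(V[t])$.}

\pf A finitely presented $B$-module has a finite resolution by finitely generated projective modules. Apply Lemma 4.2 to the last differential. By flatness, the induced $B'$-module has a shorter resolution. So the module becomes projective after finitely many steps.

By countability there is a sequence of such steps in which every finitely presented module over every stage eventually becomes projective. Over the colimit $V$ all finitely presented modules are projective, so $V$ is von Neumann regular. The equivalences follow from Lemma 4.2(c).\cqfd

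\pf[Proof of Theorem 4] For $m\geq1$ put
$$R_m=\Q[x_0,\dots,x_{m+1}]/(x_0^{m+3}+\cdots+x_{m+1}^{m+3}).$$
This Gorenstein ring is singular only at the origin. It is the homogeneous coordinate ring of a smooth hypersurface $Y$ of dimension $m$, with canonical bundle $\mathcal O(1)$. For the cone over a smooth projective variety of dimension $m$ in characteristic zero, the main theorem of [CHWW] gives
$$K_{-m}(R_m)\simeq\bigoplus_{s\geq1}H^m(Y,\mathcal O(s)).$$
By Serre duality this group is non-zero. The map $R_m\to R_m[t]$ which multiplies elements of degree $n$ by $t^n$ is the identity at $t=1$ and factors through $\Q$ at $t=0$. So it embeds $K_{-m}(R_m)$ in $NK_{-m}(R_m)$.

Propositions 4.1 and 4.3 now give a countable von Neumann regular algebra $V_m$ with $\Nil_{-m-1}(V_m)=NK_{-m}(V_m)\neq0$, and with $K_{-m}(V_m)\neq0$ if $m\geq2$. Let $V$ be the unital union of the products $V_1\times\cdots\times V_n$. It is von Neumann regular by Lemma 1.1, and each $V_m$ is a direct factor of it.\cqfd

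\pf[Proof of Corollary 5] A countable von Neumann regular ring is hereditary, since its right ideals are direct sums of ideals generated by idempotents. Each Laurent variable raises the weak and the global dimension by at most one. By (K1), $\Nil_{i-d}(V)$ is a direct summand of $\Nil_i(V[\Z^d])$. This proves the first assertion.

Let $A$ be the unital union of the products $V\times V[\Z]\times\cdots\times V[\Z^n]$. By Lemma 1.1, every finitely presented $A$-module has finite flat dimension. So $A$ is regular. It has every $V[\Z^d]$ as a direct factor, so all the groups $\Nil_i(A)$ are non-zero.\cqfd

\sect{5. Whitehead groups.}

\stat{5.1 Lemma}{If $A$ is $d$-regular and $G\in\G_r$, then $A[G]$ is $(d+r)$-regular. If $A$ is regular noetherian and $r\geq1$, then $A[G]$ is $(r-1)$-regular.}

\pf Let $M$ be an $A[G]$-module, and put $M_H=M\otimes_{A[H]}A[G]$ for a subgroup $H$. If $A[H]$ is $e$-regular, then $M_H\in\X_e$ by Lemma 2.2.

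If $G$ is a filtered union of subgroups $G_i$, then $M$ is the colimit of the $M_{G_i}$. If $G$ is an amalgamated product or an HNN extension, with edge group $H$ and vertex groups $G_v$, the Bass--Serre tree gives an exact sequence
$$0\fl M_H\fl\bigoplus_vM_{G_v}\fl M\fl0.$$
So, by Lemma 2.1, if $A[H]$ is $e$-regular for all $H\in\G_{r-1}$, then $A[G]$ is $(e+1)$-regular for all $G\in\G_r$. The first assertion follows by induction from $r=0$.

For the second we start from $r=1$. Groups in $\G_1$ are filtered unions of free groups. Their group rings over $A$ are $0$-regular, by Proposition 2.3(d) and the argument for unions.\cqfd

\pf[Proof of Theorem 6] Part (a) follows from Proposition 2.3(d) and Theorem 2.

For (b) and (c) we use Waldhausen's decomposition [W], in the non-connective form given in [V1] (see also [LT2]). Let $G$ be an amalgamated product or an HNN extension, with edge group $H$ and vertex groups $G_v$. Then there are a left-flat bimodule $S$ over $A[H]\times A[H]$, a splitting
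$$\Wh^A_j(G)\simeq W_j\oplus\Nil_{j-1}(A[H]\times A[H],S),$$
and an exact sequence
$$\bigoplus_v\Wh_j^A(G_v)\fl W_j\fl\Wh_{j-1}^A(H).$$
Moreover $\Wh^A$ commutes with filtered unions and vanishes on the trivial group.

We argue by induction on $r$, and for fixed $r$ on the construction of $G$. Let $H\in\G_{r-1}$. In (b), let $j\geq d+r-1$. Then $W_j=0$ by induction. The ring $A[H]\times A[H]$ is $(d+r-1)$-regular by Lemma 5.1, so the Nil term vanishes by Theorem 2.

In (c), let $j\geq r-2$. Again $W_j=0$. If $r\geq2$, the ring $A[H]\times A[H]$ is $(r-2)$-regular and Theorem 2 applies. If $r=1$, the group $H$ is trivial and Remark 3.4 applies.

It remains to see that (b) is optimal. Take $A=V[\Z^d]$ and $G=\Z^r\in\G_r$. By the Bass--Heller--Swan formula, $\Wh_j^A(G)$ contains $\Nil_{j-1}(V[\Z^{d+r-1}])$. By Corollary 5, this group is non-zero for every $j\leq d+r-2$.\cqfd

\sect{References:}

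\begin{list}{}{\leftmargin 54pt \labelsep 6pt \labelwidth 48pt \itemsep 0pt}
\item[{[AB]}] M. Auslander and R.-O. Buchweitz, {\sl The homological theory of maximal Cohen--Macaulay approximations}, M\'em. Soc. Math. France {\bf 38} (1989), 5--37.
\item[{[AGH]}] B. Antieau, D. Gepner and J. Heller, {\sl K-theoretic obstructions to bounded t-structures}, Invent. Math. {\bf 216} (2019), 241--300.
\item[{[Ba]}] H. Bass, {\sl Algebraic K-theory}, Benjamin (1968).
\item[{[Be]}] G. M. Bergman, {\sl Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. {\bf 200} (1974), 33--88.
\item[{[Bi]}] F. Bihler, {\sl Vogel's notion of regularity for non-coherent rings}, arXiv:math/0612569.
\item[{[BL]}] R. Burklund and I. Levy, {\sl On the K-theory of regular coconnective rings}, Selecta Math. {\bf 29} (2023), arXiv:2112.14723.
\item[{[CHWW]}] G. Corti\~nas, C. Haesemeyer, M. E. Walker and C. Weibel, {\sl K-theory of cones of smooth varieties}, J. Algebraic Geom. {\bf 22} (2013), 13--34.
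\item[{[E]}] A. I. Efimov, {\sl Theorem of the heart for Weibel's homotopy K-theory}, arXiv:2603.08653.
\item[{[L]}] H. Lenzing, {\sl Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. {\bf 108} (1969), 313--324.
\item[{[LT1]}] M. Land and G. Tamme, {\sl On the K-theory of pullbacks}, Ann. of Math. {\bf 190} (2019), 877--930.
\item[{[LT2]}] M. Land and G. Tamme, {\sl On the K-theory of pushouts}, arXiv:2304.12812.
\item[{[N]}] A. Neeman, {\sl A counterexample to vanishing conjectures for negative K-theory}, Invent. Math. {\bf 225} (2021), 427--452.
\item[{[NR]}] A. Neeman and A. Ranicki, {\sl Noncommutative localisation in algebraic K-theory I}, Geom. Topol. {\bf 8} (2004), 1385--1425.
\item[{[Sa]}] V. Saunier, {\sl The fundamental theorem of localizing invariants}, Ann. K-Theory {\bf 8} (2023).
\item[{[Sc]}] M. Schlichting, {\sl Negative K-theory of derived categories}, Math. Z. {\bf 253} (2006), 97--134.
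\item[{[V0]}] P. Vogel, {\sl Nil-groups and regularity}, manuscript (ca. 1990), with a note by A. Ranicki (2009).
\item[{[V1]}] P. Vogel, {\sl Algebraic K-theory of generalized free products and functors Nil}, J. Pure Appl. Algebra {\bf 225} (2021), 106488.
\item[{[V2]}] P. Vogel, {\sl Regular exact categories and algebraic K-theory}, arXiv:2504.08488.
\item[{[W]}] F. Waldhausen, {\sl Algebraic K-theory of generalized free products}, Ann. of Math. {\bf 108} (1978), 135--256.
\end{list}
\end{document}
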